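\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[noadjust,sort]{cite}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\let\le=\leqslant
\let\ge=\geqslant
\newcommand{\E}{\operatorname{\mathbb{E}}}
\renewcommand{\Pr}{\operatorname{\mathbb{P}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{On the Coulomb phase of ice for lattices of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
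\maketitle

\begin{abstract}
Pauling's model of ice is a uniformly random Eulerian orientation of a
lattice. It has been predicted since the 1970s that, in three or more
dimensions, its polarisation behaves on large scales like a Gaussian
divergence-free field with dipolar correlations. This behaviour is called
the Coulomb phase. We prove the prediction for every Cayley graph of
$\Z^\nu$, $\nu\ge3$, whose degree exceeds an absolute constant. This
includes the hypercubic lattice in high dimensions and three-dimensional
lattices of sufficiently long range. The degree stays fixed in the scaling
limit. The proof uses the BEST theorem to compare the trails of a random
Eulerian partition with a random walk.
\end{abstract}

\section{Introduction}

Let $S$ be a finite generating set of $\Z^\nu$ with $S=-S$ and $0\notin S$.
Let $G$ be the graph on $\Z^\nu$ in which $x$ and $y$ are adjacent when
$x-y\in S$. We call $G$ a \textit{lattice} of dimension $\nu$. It is regular
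of even degree $d=|S|$. For a finite set $V\subset\Z^\nu$, form $G_V$ by
deleting the edges with no end in $V$ and identifying all vertices outside
$V$ to a single \textit{root} $\partial$. Let $\sigma$ be a uniformly random
Eulerian orientation of $G_V$. This is Pauling's model of
ice~\cite{Pauling} on $V$, with free arrows on the boundary.

Pauling estimated the number of Eulerian orientations by treating the
constraints at different vertices as independent. Hasheminezhad, Isaev,
McKay and Zhang~\cite{HIMZ} showed that this gives the residual entropy
asymptotically for regular graphs with growing degree and few short closed
trails; see also~\cite{IMZ,BBC}. On any fixed lattice, however, the
constraints form a conservation law, which is expected to produce
correlations of infinite range.

For a directed edge $e$, write $e^-$ for its tail, $e^+$ for its head and
$s_e=e^+-e^-$. The \textit{dipole moment} at $x$ is
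$m(x)=\frac12\sum_{e\ni x}s_e$. Let $\Omega\subset\R^\nu$ be a bounded
Lipschitz domain and take $V=V_R=\Z^\nu\cap R\Omega$. For
$A\in C_c^\infty(\Omega;\R^\nu)$, define
\[
 X_R(A):=R^{-\nu/2}\sum_{x\in V_R}A(x/R)\cdot m(x).
\]
The following is a precise form, for our lattices, of a prediction that goes
back to Stillinger and Cotter~\cite{SC} and Youngblood and Axe~\cite{YA}.

\begin{conj}[Coulomb phase]\label{Conj}
For a lattice of dimension $\nu\ge3$, there is a symmetric positive definite
matrix $\kappa$ such that, for all $\Omega$ and $A$, the variable $X_R(A)$
converges in distribution as $R\to\infty$ to a centred Gaussian of variance
\[
 v(A):=\min_{U\in H^1_0(\Omega)}\int_\Omega (A+\grad U)\cdot\kappa(A+\grad U).
\]
\end{conj}

This prediction explains the pinch points seen in neutron scattering from
spin ice~\cite{Fennell}; see Henley~\cite{Henley} for a survey. In two
dimensions the arrows are described by a height function. Convergence to the
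Gaussian free field was proved for dominoes by Kenyon~\cite{Kenyon}, and for
a range of six-vertex models by Duminil-Copin, Kozlowski, Lammers and
Manolescu~\cite{DKLM}. Those proofs use planarity and exact solvability. In
higher dimensions, Chandgotia, Sheffield and Wolfram~\cite{CSW} proved a
large deviation principle for dimers on $\Z^3$ and posed the analogue of
Conjecture~\ref{Conj}. Kenyon and Wolfram~\cite{KW} studied dimers in a limit
where the multiplicity tends to infinity.

We establish Conjecture~\ref{Conj} for every lattice of sufficiently large
degree. No symmetry or reflection positivity is assumed. We have not computed
the threshold, and the result does not cover the simple cubic lattice or the
4-regular networks of real ice.

\section{Main results}

\begin{thm}\label{T:main}
There is an absolute constant $d_0$ such that Conjecture~\ref{Conj} holds for
every lattice of dimension $\nu\ge3$ and degree $d\ge d_0$. Moreover,
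$\E X_R(A)^2\to v(A)$.
\end{thm}

Since $X_R(A)$ is linear in $A$, the theorem gives joint convergence for any
finite number of fields. We derive it in Section~\ref{S:proof} from
Lemmas~\ref{L:energy}, \ref{L:closed} and~\ref{L:lindeberg}. Two corollaries
are proved in Section~\ref{S:cor}.

\begin{cor}\label{C:dipolar}
Under the conditions of Theorem~\ref{T:main}, let $\varGamma_\Omega$ be the
Dirichlet Green function of $-\dv\kappa\grad$ in $\Omega$. If $A$ and $A'$
have disjoint supports, then
\[
 \E X_R(A)X_R(A')\to-\iint\bigl(\kappa A(x)\cdot\grad_x\bigr)
 \bigl(\kappa A'(y)\cdot\grad_y\bigr)\varGamma_\Omega(x,y)\,dx\,dy .
\]
\end{cor}

\begin{cor}\label{C:cubic}
Let $G$ be the nearest-neighbour lattice $\Z^\nu$ with $\nu$ sufficiently
large, or the lattice on $\Z^3$ with $S=\{s:0<\|s\|_\infty\le\ell\}$ and
$\ell$ sufficiently large. Then the limit of $X_R$ is a positive multiple of
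vector-valued white noise on $\Omega$, projected orthogonally onto the
divergence-free fields.
\end{cor}

\subsection{Proof of Theorem \ref{T:main}}\label{S:proof}

We use the Eulerian partitions of~\cite{LW,HIMZ}. Given $\sigma$, choose
independently at each $x\in V$ a uniform bijection from the incoming edges to
the outgoing edges. This \textit{pairing} partitions the edges into
\textit{open} trails, which run from $\partial$ to $\partial$, and
\textit{closed} trails, which avoid $\partial$. Let $H$ be the digraph formed
by the edges of the open trails. Every orientation has the same number of
pairings, so:
\begin{itemize}[noitemsep]
\item[(P1)] given the undirected trails, their directions are independent and
uniform;
\item[(P2)] given $(\sigma,H)$, the pairing of $H$ is uniform among those with
no closed trail.
\end{itemize}

For a function $g$ on edges and a trail $T$, write $g(T)=\sum_{e\in T}g_e$.
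Put
\begin{equation}\label{eq:a}
 a_e=\tfrac12\bigl(A(e^+/R)+A(e^-/R)\bigr)\cdot s_e,\qquad I_T=R^{-\nu/2}a(T),
\end{equation}
so that $X_R(A)=\sum_TI_T$. We will show that
\begin{align}
 \E\sum_{T\text{ closed}}I_T^2&\to0,\label{eq:goal1}\\
 \E\Bigl(\,\sum_{T\text{ open}}I_T^2\Bigm|\sigma,H\Bigr)&\to v(A)
   \quad\text{in }L^1,\label{eq:goal2}\\
 \E\sum_{T\text{ open}}I_T^2\min\{1,|I_T|\}&\to0.\label{eq:goal3}
\end{align}
Statement \eqref{eq:goal1} is part of Lemma~\ref{L:closed}, and
\eqref{eq:goal3} is Lemma~\ref{L:lindeberg}. Statement \eqref{eq:goal2}
follows from Lemmas~\ref{L:best}(b), \ref{L:energy} and~\ref{L:closed}.

Let $X=\sum_{T\text{ open}}I_T$ and $\varphi(t)=\E e^{itX}$. Averaging over
the direction of each trail by (P1),
\[
 \varphi'(t)=\frac i2\,\E\Bigl(e^{itX}\sum_{T\text{ open}}
 I_T\bigl(1-e^{-2itI_T}\bigr)\Bigr)
 =-t\,\E\Bigl(e^{itX}\sum_{T\text{ open}}I_T^2\Bigr)+o(1),
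\]
by \eqref{eq:goal3}, uniformly for bounded $t$. Since $X$ is determined by
$(\sigma,H)$, \eqref{eq:goal2} gives $\varphi'(t)=-t\,v(A)\varphi(t)+o(1)$.
Hence $\varphi(t)\to e^{-v(A)t^2/2}$. By (P1), \eqref{eq:goal1} and
\eqref{eq:goal2}, we also have $X_R(A)-X\to0$ in $L^2$ and $\E X^2\to v(A)$.
This proves Theorem~\ref{T:main}.

The main task is \eqref{eq:goal2}. Section~\ref{S:best} expresses its left
side through the random walk on $H$. Section~\ref{S:open} shows that $H$ is
well connected; this is where large degree is needed. Section~\ref{S:local}
shows that $H$ has a unique local limit, and Section~\ref{S:hom} homogenises
the walk.

\subsection{Proofs of the corollaries}\label{S:cor}

\begin{proof}[Proof of Corollary \ref{C:dipolar}]
We have $v(A)=\int A\cdot\kappa A-\br{\dv\kappa A,\varGamma_\Omega\dv\kappa A}$.
Polarise the convergence of second moments and integrate by parts.
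\end{proof}

\begin{proof}[Proof of Corollary \ref{C:cubic}]
In Section~\ref{S:hom}, $p\cdot\kappa p$ is identified as the energy of the
unique harmonic function of slope $p$ on the local limit of $H$. So $\kappa$
is invariant under permutations and sign changes of the coordinates, and is
therefore scalar. The orthogonal complement of $\grad H_0^1(\Omega)$ in $L^2$
is the space of divergence-free fields.
\end{proof}

\section{Euler tours and random walks}\label{S:best}

Let $D$ be a finite connected digraph with root $\partial$, in which each
vertex $x$ has in-degree and out-degree $d_x$. Isolated vertices are always
discarded, and functions on vertices vanish at $\partial$. Put
\[
 \nabla_ef=f(e^+)-f(e^-),\qquad Lf(x)=-\sum_{e^-=x}\nabla_ef,\qquad
 \calE(f)=\sum_e(\nabla_ef)^2=2\br{f,Lf},
\]
where $L$ is indexed by the vertices other than $\partial$. The Green matrix
$\varGamma=L^{-1}$ is non-negative. We extend it by zero to $\partial$, and for
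edges we write $\varGamma(e,e')=\varGamma(e^+,e'^-)$. With
$\|w\|_D=\sup_f\br{w,f}/\calE(f)^{1/2}$, we have
\begin{equation}\label{eq:dual}
 \calE(\varGamma w)^{1/2}\le2\|w\|_D,\qquad
 \br{w',\varGamma w}\le2\|w'\|_D\|w\|_D .
\end{equation}

Call an edge function \textit{centred} if it sums to zero over the edges
leaving each $x\ne\partial$. For any edge function $g$, let $u_g=\varGamma w$,
where $w(x)=\sum_{e^-=x}g_e$. Then $\hat g:=g+\nabla u_g$ is centred, and
\begin{equation}\label{eq:hat}
 \sum_e\hat g_e^2=\sum_eg_e\bigl(g_e+2u_g(e^+)\bigr)
 =\sum_eg_e^2+2\sum_{e,e'}g_e\varGamma(e,e')g_{e'} .
\end{equation}

Let $Z(D)$ be the number of pairings of $D$ with no closed trail. Each extends
to an Euler tour in $(d_\partial-1)!$ ways. So the BEST theorem~\cite{BEST}
and the matrix-tree theorem give
\begin{equation}\label{eq:best}
 Z(D)=\det L\,\prod_{x\ne\partial}(d_x-1)!\,.
\end{equation}
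For a disconnected digraph both sides are zero. Define
\begin{align*}
 \varLambda(g)&=\sum_Tg(T)^2\,\frac{Z(D-T)}{Z(D)},\\
 \varTheta(g)&=\sum_eg_e^2\varGamma(e,e)
 +\sum_{e,e'}g_eg_{e'}\varGamma(e,e')\varGamma(e',e),
\end{align*}
where $T$ runs over all closed trails of $D$ that avoid $\partial$.

\begin{lemma}\label{L:best}
Choose a pairing of $D$ uniformly among those with no closed trail.
\begin{itemize}[noitemsep]
\item[(a)] If $e^-=\partial$ and $e'\ne e$, then $e'$ lies on the trail of $e$
with probability $\varGamma(e,e')$.
\item[(b)] $\E\sum_{T\text{ open}}g(T)^2=\sum_e\hat g_e^2-2\varLambda(g)$.
\item[(c)] $\varLambda(g)\le\varTheta(g)+\sum_{T,T'}g(T)g(T')Z(D-T-T')/Z(D)$,
where the sum is over ordered pairs of edge-disjoint closed trails.
\end{itemize}
\end{lemma}
\begin{proof}
To \textit{cut} an edge $e$ is to replace it by $(e^-,\partial)$ and
$(\partial,e^+)$. Call the result $D^e$. This adds $1$ to the entry
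$(e^-,e^+)$ of $L$. The number $Z(D^e)$ counts the pairings of $D$ in which
every closed trail contains $e$. Put
$\ell(e,e')=\sum_{T\ni e,e'}Z(D-T)/Z(D)$. By \eqref{eq:best},
\[
 1+\ell(e,e)=Z(D^e)/Z(D)=1+\varGamma(e,e).
\]

(a) We may assume $e^+,e'^-\ne\partial$. Let $D'$ be obtained by exchanging
the heads of $e$ and $e'$. Then
$Z(D')/Z(D)=1+\varGamma(e',e')-\varGamma(e,e')$. We also get $D'$ from
$D^{e'}$ by joining the first half of $e'$ to $e$. Hence $Z(D^{e'})-Z(D')$
counts the pairings of $D^{e'}$ with no closed trail in which the trail of $e$
ends with that half. These are exactly the pairings to be counted in~(a).

(b) The cofactor $\varGamma(e^+,y)\det L$ does not involve column $e^+$, so it
is unchanged by cutting $e$. Applying (a) in $D^e$, we obtain for $e'\ne e$
\[
 \Pr(e'\text{ comes after }e\text{ on the same trail})+\ell(e,e')
 =\varGamma(e,e').
\]
Multiply by $2g_eg_{e'}$, sum, and use \eqref{eq:hat}.

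(c) For $e\ne e'$, the number $Z(D^{e,e'})-Z(D^e)-Z(D^{e'})+Z(D)$ equals the
number of pairings with exactly two closed trails, one through each of $e$ and
$e'$, minus $Z(D)\ell(e,e')$. By \eqref{eq:best} it also equals
\[
 Z(D)\bigl(\varGamma(e,e)\varGamma(e',e')-\varGamma(e,e')\varGamma(e',e)\bigr).
\]
Multiplying by $g_eg_{e'}$ and summing shows that the right side of (c)
exceeds the left by $\bigl(\sum_eg_e\varGamma(e,e)\bigr)^2$.
\end{proof}

\begin{lemma}\label{L:occupation}
If $\|1_W\|_D^2\le\beta|W|^{5/3}$ for all vertex sets $W$, then
$\sum_{y\in W}\varGamma(x,y)\le3\beta|W|^{2/3}$ for all $x$ and $W$.
\end{lemma}
\begin{proof}
Let $f=\min\{\varGamma(x,\cdot),t\}$. Then $L^{\mathsf T}f\ge0$, and
$\br{1,L^{\mathsf T}f}=\br{L1,f}\le\br{L1,\varGamma(x,\cdot)}=1$. So
$\calE(f)\le2t$. For $W_t=\{y:\varGamma(x,y)\ge t\}$ we get
$t^2|W_t|^2\le2t\beta|W_t|^{5/3}$. Thus the $j$-th largest value of
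$\varGamma(x,\cdot)$ is at most $2\beta j^{-1/3}$.
\end{proof}

We will also \textit{explore} an open trail one edge at a time. Suppose it
starts with $e$. A \textit{step} along an edge $e'$ leaving $e^+$ deletes $e$
and moves the tail of $e'$ to $\partial$. The step is \textit{possible} if the
new digraph is connected. Following the trail gives a sequence of possible
steps. After each, the remaining pairing is uniform among those with no closed
trail, so Lemma~\ref{L:best} applies again.

\section{Open trails}\label{S:open}

In this section we show that the closed trails make only small holes in the
lattice. Distances, diameters and balls $B(x,r)$ refer to the graph metric of
$G$. Until Section~\ref{S:green}, $C$ denotes absolute constants.

\subsection{Cutting edges}

For a set $K$ of edges of $G_V$, let $\Pr_K$ be the law of the orientation and
pairing in the graph where each edge $xy\in K$ is replaced by $x\partial$ and
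$\partial y$. Properties (P1) and (P2) still hold. The half-edges at $\partial$
are called \textit{terminals}. Let $q_i$ be the indicator that terminal $i$ is
directed into $\partial$.

For a finite edge set $F$, let $F'$ consist of its edges that belong to $G_V$
but not to $K$, and define
\[
 Y(F)=|F'|-|\{\text{open trails meeting }F'\}| .
\]
Then $Y$ is superadditive on disjoint sets, and $Y(F)$ is at least the number
of edges of $F$ on closed trails.

\begin{lemma}\label{L:cut}
Let $F$ be a set of edges of $G_V$ disjoint from $K$. Under $\Pr_{K\cup F}$,
let $Y^*$ count the open trails with both ends among the $2|F|$ new terminals.
\begin{itemize}[noitemsep]
\item[(a)] $\Pr_K$ is $\Pr_{K\cup F}$ conditioned on the two halves of each
edge of $F$ being directed consistently. This event has probability at least
$2^{-|F|}$.
\item[(b)] Under $\Pr_K$, increasing functions of disjoint sets of the $q_i$
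have non-positive covariance.
\item[(c)] $\E_Kz^{Y(F)}\le\exp(2z\E_{K\cup F}Y^*)$ for $z\ge1$.
\end{itemize}
\end{lemma}
\begin{proof}
Given the undirected trails of the cut graph, let $c\le Y^*$ be the number of
closed trails created by rejoining $F$. By (P1), the halves are consistent with
probability $2^{c-|F|}$. This gives (a). After rejoining, $Y(F)=Y^*$, so
\begin{equation}\label{eq:glue}
 \E_Kz^{Y(F)}=\frac{\E_{K\cup F}(2^cz^{Y^*})}{\E_{K\cup F}2^c}
 \le\E_{K\cup F}(2z)^{Y^*}.
\end{equation}

A polynomial is \textit{stable} if it has no zero with all variables in the
open upper half-plane. Give each vertex of $V$ and each terminal its own
variable. The product of $z_x+z_y$ over the edges $xy$ is stable. So is its
coefficient of $\prod_{x\in V}z_x^{d/2}$, being non-zero and obtained by
differentiating and setting variables to zero. This coefficient is a multiple
of the generating function of $(q_i)$. A law on $\{0,1\}^n$ with stable
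generating function is negatively associated~\cite{BBL}, which is~(b).

Apply this with $K\cup F$ cut. Setting the new variables to $z$ and the others
to $1$, and using (P1), we find that
\[
 \E_{K\cup F}\,z^{Y^*}\bigl((1+z)/2\bigr)^{2|F|-2Y^*}
\]
has only non-positive real zeros. Every $w\notin(-\infty,0]$ equals
$4z/(1+z)^2$ for some $z\notin(-\infty,0]$. So $\E_{K\cup F}w^{Y^*}$ also has
only non-positive real zeros, and $Y^*$ is distributed as a sum of independent
Bernoulli variables. Now (c) follows from \eqref{eq:glue}.
\end{proof}

\subsection{Sparse sets and holes}

We will choose a small absolute constant $\delta>0$, then a large integer $J$,
and then $d_0$. Put $k=\lfloor\delta d\rfloor$. Partition $S$ into symmetric
classes of size between $4k$ and $8k$. For each pair $\pm t\in S$, choose $k$
other elements of its class, no two of which differ by $t$. They give each edge
$e=\{x,x+t\}$ a family of $k$ internally disjoint \textit{detours}
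\[
 x,\ x+s,\ x+s+t,\ x+t .
\]
Every edge lies on at most $17k$ detours. Let $N(e)$ be the set of $3k$ edges
on the detours of $e$, and let $N(E)=\bigcup_{e\in E}N(e)$.

A finite edge set $E$ is \textit{sparse} if its edges are at mutual distance at
least $3$, and every ball of radius $r\ge1$ meets at most $Jr^{1/4}$ of them.
Define $\|\cdot\|_G$ as in Section~\ref{S:best}, using finitely supported
functions on $G$.

\begin{lemma}\label{L:sparse}
Let $E$ be sparse and let $w(x)$ be the number of edges of $N(E)$ at $x$. Then
$\|w\|_G^2\le C\delta k|E|$.
\end{lemma}
\begin{proof}
Let $P$ be the transition matrix of simple random walk on $G$. We claim that
\begin{equation}\label{eq:heat}
 P^n(x,y)\le\min\{1/d,\,Cn^{-3/2}\}\qquad(n\ge1).
\end{equation}
The first bound is clear. On the torus $(\R/\Z)^\nu$, let $\hat P$ be the
Fourier transform of $P$. Let $\theta(\xi)$ be the average of
$\operatorname{dist}(s\cdot\xi,\Z)^2$ over $s\in S$, and let
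$\calU(t)=\{\theta<t\}$. We have $8\theta\le1-\hat P\le20\theta$ and
$\int\hat P^2=1/d$, so $|\calU(1/40)|\le4/d$. Since $\sqrt\theta$ is
subadditive, the $n$-fold sumset of $\calU(t)$ lies in $\calU(n^2t)$. Kneser's
inequality $|W+W'|\ge\min\{1,|W|+|W'|\}$ for non-empty open subsets of a
torus~\cite{Kneser} now gives $|\calU(t)|\le C\sqrt t/d$ for $t\le1/40$.

For $t\le1/(4d)$, the lift of $\calU(t)$ to $\R^\nu$ is the disjoint union of
the ellipsoids $\sum_s(s\cdot\xi-n_s)^2<dt$ over integer vectors $(n_s)$. Each
has volume proportional to $(t-t_0)_+^{\nu/2}$ for some $t_0\ge0$. Hence
$|\calU(t)|\le(4dt)^{3/2}|\calU(1/(4d))|$ in this range, and so
$|\calU(t)|\le Ct^{3/2}$ for all $t$. The set $\{1+\hat P<t\}$ lies in a
translate of $\calU(t/2)$. Therefore $\int|\hat P|^n\le Cn^{-3/2}$, proving
\eqref{eq:heat}.

Let $W$ be the set of ends of edges of $E$. Then $w\le k1_W+2dP1_W$, so
\[
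 \|w\|_G^2=\frac1d\sum_{n\ge0}\br{w,P^nw}
 \le C|E|\Bigl(\frac{k^2}d+dJ\sum_{n\ge1}n^{1/4}\min\{d^{-1},n^{-3/2}\}\Bigr).
\]
The last sum is $O(d^{-1/6})$, which suffices for large $d$.
\end{proof}

Let $\calB$ be a finite set of \textit{bad} edges; the others are
\textit{good}. The \textit{core} $\calC$ is the infinite component of the
subgraph induced by the vertices at distance at least $3$ from $\calB$. The
components of $G-\calC$ are \textit{holes}. Part (a) of the next lemma follows
Tim\'ar's method~\cite{Timar}, and part (b) uses the binary trees of
R\'ath~\cite{Rath}.

\begin{lemma}\label{L:holes}
(a) Any two core vertices adjacent to a hole $Q$ are joined by a path of good
edges within distance $2$ of $Q$.

(b) Suppose $\calB$ is random and $\Pr(E\subseteq\calB)\le e^{-k|E|/20}$ for
every sparse $E$. Then $\Pr(x\notin\calC)\le e^{-k/30}$. For $r\ge r_*(J)$, the
vertex $x$ lies in a hole of diameter at least $r$ with probability at most
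$\exp(-dr^{1/8})$.
\end{lemma}
\begin{proof}
Both $Q$ and its complement are connected, so the edge boundary of $Q$ is a
minimal cut. Link two of its edges if they lie on a common square
$x,x+s,x+s+t,x+t$. A component under linking meets every square evenly. Modulo
squares, any cycle can be translated away from $Q$. So the component meets every
cycle evenly and is itself a cut. Hence there is only one component. Each square
through a boundary edge contains a core vertex, and so has no bad edge. This
proves~(a).

A \textit{chain} is a sequence of ends of bad edges with consecutive distances
at most~$6$. For an extreme point $s$ of $S$, the lines in direction $s$ are
geodesics. Every vertex of $Q$ lies on such a line between two boundary
vertices of $Q$. So if $Q$ has diameter $r$, its boundary has diameter at least
$r/3$. Each boundary vertex is within distance $2$ of $\calB$. By the previous
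paragraph, there is a chain of diameter at least $r/3-4$ within distance $2$
of~$Q$.

Let $r_n=20J\cdot100^n$. Let $\mathcal A_n(y)$ be the event that a chain joins
$B(y,r_n)$ to the complement of $B(y,2r_n)$. A ball of radius $10^4r_n$ can be
covered by $C^d$ balls of radius $r_n$. Indeed, this holds in the
nearest-neighbour lattice $\Z^{d/2}$ by comparing volumes, and $G$ is a quotient
of that lattice.

Suppose $\mathcal A_n(y)$ holds with $n\ge1$. Take points of the chain whose
distances from $y$ are within $6$ of $\frac54r_n$ and $\frac74r_n$, and cover
them by balls $B(y_i,r_{n-1})$ from a fixed cover. Then
$\mathcal A_{n-1}(y_1)$ and $\mathcal A_{n-1}(y_2)$ hold. The balls
$B(y_i,3r_{n-1})$ lie in $B(y,2r_n)$ and are at least $r_n/4$ apart. Iterating
gives $2^n$ balls at level $0$. Each contains $J$ bad edges at mutual distance
at least $3$. The resulting set of $J2^n$ edges is sparse, since a ball of
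radius less than $r_{i+1}/8$ meets at most one ball at level $i$. Therefore
\[
 \Pr(\mathcal A_n(y))\le\bigl(C^dd^{CJ^2}e^{-kJ/20}\bigr)^{2^n}.
\]
By choosing $J$ large in terms of $\delta$, we make the bracket less than
$e^{-C'd}$ for any given absolute $C'$, once $d$ is large.

A hole of large diameter $r$ containing $x$ implies one of $C^d$ events
$\mathcal A_n(y)$, where $n$ is maximal with $r_n\le r/20$. Since
$\log2/\log100>1/8$, summing over diameters gives the tail bound. A hole of
diameter less than $r_*$ requires a bad edge within distance $r_*+2$ of $x$.
This has probability at most $d^{Cr_*}e^{-k/20}$, which gives the other bound.
\end{proof}

\subsection{The induction}

The next lemma is proved by induction on the number of uncut edges. This is
similar in spirit to pinning arguments for the Heisenberg
ferromagnet~\cite{OpenAI}, although we use no result from there.

\begin{lemma}\label{L:key}
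For all $V$, $K$ and sparse $E$, we have
$\Pr_K\bigl(Y(N(E))\ge k|E|/4\bigr)\le e^{-k|E|/2}$.
\end{lemma}
\begin{proof}
Let $F$ be the set of uncut edges of $G_V$ in $N(E)$. If $F=\emptyset$, there is
nothing to prove. Otherwise we work under $\Pr_{K\cup F}$, for which the lemma
holds by induction. Define
\begin{equation}\label{eq:bad}
 \calB=\{e:\text{at least $k/2$ detours of $e$ use an edge of a closed trail}\}.
\end{equation}
This set is determined by $H$, and Lemma~\ref{L:holes}(b) applies to it.

Let $f\ge0$ be a function on the vertices of $H$, taken to be zero outside $V$.
Averaging over the surviving detours of each good edge gives
\[
 \sum_{e\text{ good}}(\nabla_ef)^2\le C\calE(f),
\]
where $\calE$ is the energy in $H$. (For a cut edge, the difference of $f$ is
bounded by the sum of the differences along its two halves.)

Let $f^\circ=f$ on $\calC$. On a hole $Q$, let $f^\circ$ be the value of $f$ at
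the lexicographically first core vertex adjacent to $Q$. Let $n_Q$ be the number
of edges within distance $2$ of $Q$. Put $c_e=d^3n_Q^2$ if $e$ has an end in a
hole $Q$, and $c_e=1$ otherwise. An edge is within distance $2$ of at most $d^3$
holes, so Lemma~\ref{L:holes}(a) and Cauchy--Schwarz give
\[
 \sum_{e\in G}(\nabla_ef^\circ)^2/c_e\le C\calE(f).
\]
A ball of radius $r$ has at most $\min\{(d+1)^r,(2r+1)^{d/2}\}$ vertices. Using
the first bound for bounded $r$ and the second for large $r$,
Lemma~\ref{L:holes}(b) gives $\E c_e\le2$.

Let $w$ be as in Lemma~\ref{L:sparse}. There is a deterministic flow $j$ on $G$
with $\sum j_e^2=\|w\|_G^2$ and $\br{w,h}=\sum j_e\nabla_eh$ for all finitely
supported $h$. Since $\br{w1_\calC,f}\le\br{w,f^\circ}$, we obtain
\[
 \E\|w1_\calC\|_H^2\le C\,\E\sum_ec_ej_e^2\le C\delta k|E| .
\]
At most $\sum_{x\notin\calC}w(x)$ of the trails counted by $Y^*$ start or finish
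outside the core. We bound the others by (P2), Lemma~\ref{L:best}(a) and
\eqref{eq:dual}. This gives
\[
 \E_{K\cup F}Y^*\le6k|E|e^{-k/30}+2\E\|w1_\calC\|_H^2\le C\delta k|E| .
\]
By Lemma~\ref{L:cut}(c) with $z=e^4$, the required probability is at most
$\exp((C\delta-1)k|E|)$. Choose $\delta$ so that $C\delta\le\frac12$.
\end{proof}

\subsection{Bounds on the Green function}\label{S:green}

From now on $G$ is fixed. Constants may depend on $G$, on test functions and on
an arbitrarily small fixed $\eps>0$, but not on $V$ or $K$. Write
$\br x=1+|x|$. For a function on $\Z^\nu$, let $\nabla f(x)\in\R^\nu$ be the
vector of forward coordinate differences.

Use the holes defined by \eqref{eq:bad}. Let $c_0$ be the largest distance from
$0$ to a coordinate vector. Let $\rho(x)$ be $c_0+3$ plus the largest diameter
of a hole meeting $B(x,c_0)$, if any. All moments of $\rho(x)$ are uniformly
bounded.

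For a function $f$ on $H$, let $\tilde f(x)=f(x)$ if $x$ is in $\calC$ or is
joined to it by a path of $H$ avoiding $\partial$. Otherwise let
$\tilde f(x)=f^\circ(x)$. If $K=\emptyset$, then $\tilde f=f$ at every vertex
$x$ of $H$ with $B(x,\rho(x))\subseteq V$. Let $f^\sharp(x)$ be the sum of
$|\nabla_ef|$ over the edges of $H$ meeting $B(x,\rho(x))$. A path of $H$
leaving a hole reaches either $\calC$ or $\partial$. So
$|f|\le|\tilde f|+f^\sharp$ on $H$. By Lemma~\ref{L:holes}(a) and
Cauchy--Schwarz, we also have
\begin{equation}\label{eq:sharp}
 |\nabla\tilde f|\le Cf^\sharp,\qquad
 \sum_x\rho(x)^{-2\nu-1}f^\sharp(x)^2\le C\calE(f).
\end{equation}
For $w\ge0$, put $\calI(w)=\sum_{x,y}w(x)w(y)\br{x-y}^{2-\nu}$.

\begin{lemma}\label{L:green}
For each $o\in\Z^\nu$ there is a random variable $\Xi$, with all moments
uniformly bounded, such that for all $r\ge1$, all $w\ge0$ supported in $B(o,r)$,
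and all $f$ and $x$,
\begin{gather}
 \br{w,|\tilde f|}^2\le\Xi r^\eps\calI(w)\calE(f),\label{eq:hardy}\\
 \|w\|_H^2\le\Xi r^\eps\calI(w),\qquad
 \varGamma(x,o)\le\Xi\br{x-o}^{-1/3}.\label{eq:green}
\end{gather}
If $|K|\le1$, then \eqref{eq:green} also holds for every digraph obtained from
$H$ by exploring part of one open trail and taking at most one further possible
step.
\end{lemma}
\begin{proof}
Take $\Xi=C\sup_x\rho(x)^{2\nu+1}\br{x-o}^{-\eps}$. The standard potential
estimate on $\Z^\nu$ bounds $|\tilde f(x)|$ by
$C\sum_y\br{x-y}^{1-\nu}|\nabla\tilde f(y)|$. So both $|f(x)|$ and
$|\tilde f(x)|$ are at most $C\sum_y\br{x-y}^{1-\nu}f^\sharp(y)$. For
$x,z\in B(o,r)$,
\[
 \sum_y\br{x-y}^{1-\nu}\br{z-y}^{1-\nu}\br{y-o}^\eps\le Cr^\eps\br{x-z}^{2-\nu}.
\]
Cauchy--Schwarz and \eqref{eq:sharp} now give the first two inequalities.

By the maximum principle, if $\varGamma(x,o)>0$ there is a path from $x$ to $o$
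on which $\varGamma(\cdot,o)\ge\varGamma(x,o)$. Let $r=\br{x-o}$. Let $w$
indicate one vertex of this path at each distance $0,\ldots,r-1$ from $o$. Then
$\calI(w)\le Cr\log(2r)$, and \eqref{eq:dual} gives
$r\varGamma(x,o)\le2\|w\|_H\|1_{\{o\}}\|_H$. This proves the third inequality.

For the last assertion, use the bad set $\{e:Y(N(e))\ge k/4\}$.
Lemma~\ref{L:holes}(b) applies by Lemma~\ref{L:key} and superadditivity. A good
edge retains a detour after we delete all closed trails, any one open trail and
two more edges. This is all that the proof of \eqref{eq:sharp} requires.
\end{proof}

\begin{lemma}\label{L:decay}
(a) Under $\Pr_K$, two terminals at distance $r$ lie on the same trail with
probability at most $Cr^{-1/3}$.

(b) If $K=\emptyset$, a given edge lies on a closed trail of diameter at least
$r$ with probability at most $Cr^{-1/3}$.

(c) If $K=\emptyset$ and $V=V_R$, then with probability $1-R^{-\omega(1)}$ all
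the digraphs $D$ in Lemma~\ref{L:green} satisfy
$\|w\|_D^2\le R^\eps\|w\|_1^{5/3}\|w\|_\infty^{1/3}$ for all $w\ge0$.
\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{L:best}(a) and \eqref{eq:green}. For (b), cut
the edge, which costs a factor of at most $2$. Explore the trail that starts at
the cut until it is at distance $r/2$. The conditional probability that it ends
at the other half of the edge is then at most $C\Xi r^{-1/3}$. Part (c) follows
from $\calI(w)\le C\|w\|_1^{5/3}\|w\|_\infty^{1/3}$, which holds for $\nu\ge3$.
\end{proof}

\section{Local statistics}\label{S:local}

Let $f$ be a \textit{local} function of $\sigma$, that is, one depending on
finitely many edges. Let $f_Q$ be the average of its translates over a cube
$Q\subseteq V$. Translates that involve an edge in $K$ or outside $G_V$ are
omitted. The proof below adapts Sheffield's cluster swapping~\cite{Sheffield}.

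\begin{lemma}\label{L:local}
Let $K=\emptyset$. There is a constant $\mu(f)$ such that
$\E|f_Q-\mu(f)|\to0$ as $|Q|\to\infty$, uniformly over $V\supseteq Q$.
\end{lemma}
\begin{proof}
\textit{Step 1: concentration.}
Under any $\Pr_K$, cut the supports of two translates of $f$ at distance $r$.
Any function of the terminals of one support becomes increasing when
$C\sum q_i$ is added. So Lemma~\ref{L:cut}(b) bounds the covariance of bounded
functions of the two sets of terminals by
$C\sum_{i,j}|\operatorname{Cov}(q_i,q_j)|$. This is $O(r^{-1/3})$ by (P1) and
Lemma~\ref{L:decay}(a). Rejoining the edges conditions on one event for each
support, and the probability of their intersection is bounded below. Hence the
two translates have covariance $O(r^{-1/3})$ under $\Pr_K$. Thus
$\operatorname{Var}_Kf_Q\to0$, uniformly in $V$ and~$K$.

A large cube can be almost tiled by smaller ones. So it remains to show that
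$\E f_Q$ is asymptotically the same for any two sets $V,V'\supseteq Q$. Take
independent samples $\sigma,\sigma'$ for these sets. Let $\Delta$ consist of the
edges on which they differ, directed by $\sigma$. It is balanced in $V\cap V'$,
and we give it a uniform pairing there. To \textit{swap} a trail of $\Delta$ is
to exchange $\sigma$ and $\sigma'$ on it.

Translate by a uniform point of $Q$ and pass to a subsequential local limit.
This gives a stationary configuration on $G$, and we must show that
$\E f(\sigma)=\E f(\sigma')$. Swapping the finite trails preserves its law. It
therefore suffices to show that swapping all infinite trails preserves
$\E f(\sigma)$.

\smallskip
\textit{Step 2: $\Delta$ has at most one infinite component.}
Before taking the limit, call $e$ bad if $N(e)$ lies in both graphs and no
detour of $e$ lies in $\Delta$. Let $E$ be a sparse set of edges with $N(E)$ in
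both graphs. Apply Lemma~\ref{L:key} to $\sigma'$ with its own pairing. If
$Y(N(E))<k|E|/4$, then at least $k|E|/2$ detours consist of edges whose trails
meet $N(E)$ only once. By (P1), these lie in $\Delta$ independently with
probability $1/8$. So all edges of $E$ are bad with probability at most
\[
 e^{-k|E|/2}+(7/8)^{k|E|/2}\le e^{-k|E|/20}.
\]
By Lemma~\ref{L:holes}, with probability tending to $1$ as $r\to\infty$, any two
paths of $\Delta$ from $B(0,r)$ to the complement of $B(0,2r)$ are connected in
$\Delta$ within $B(0,4r)$. This passes to the limit.

\smallskip
\textit{Step 3: trails of positive density.}
Every trail has a spatial density. To see this, colour the trails independently
and apply the ergodic theorem before and after recolouring one of them.

Fix $n$ and let $|K|\le n$. Before the limit, swap any collection of segments of
trails whose ends are midpoints of edges of $K$. When $K$ is cut in both
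samples, each such swap preserves the law and is specified by a set of new
terminals. By Lemma~\ref{L:cut}(a), the modified $\sigma$ therefore has density
at most $16^n$ with respect to $\Pr_K$, however the swap is chosen. By Step~1,
no such swap changes $f_Q$ by more than $o(1)$, with probability $1-o(1)$ as
$|Q|\to\infty$. This is uniform in $K$ and passes to the limit.

Now let $K$ consist of $n$ independent uniform edges of $Q$. For any infinite
trail, consider its edges in $Q$ that do not lie between two edges of $K$ on the
trail. Their expected number is $O(|Q|/n)$. Letting $|Q|\to\infty$ and then
$n\to\infty$, we see that swapping a bounded number of infinite trails does not
change the spatial mean of $f$. Apply this to the trails of density at least
$\eta$ and let $\eta\to0$. So swapping all trails of positive density preserves
$\E f(\sigma)$.

\smallskip
\textit{Step 4: all infinite trails look alike.}
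After that swap, swap each infinite trail $T$ of density zero independently with
probability $t$, and let $\xi_T$ be the indicator of doing so. Call the first
orientation $\sigma_t$.

Restrict the configuration to a cube $Q$ with $n$ boundary edges. Compare it
with two independent samples on $G_Q$ whose difference is uniformly paired. By
Lemma~\ref{L:cut}(a), the density was at most $4^n$ before swapping, so it is at
most $8^n$ afterwards. Hence the relative entropy of the pairing in $Q$, given
the orientations, is $o(|Q|)$. This entropy is superadditive over subcubes, so
by stationarity it vanishes. Thus the pairings at the vertices are still
independent and uniform given the orientations.

Let $\phi$ be a bounded function of the configuration as seen from an edge of
$\Delta$. Moving one step along the trail preserves the measure. So the forward
and backward averages of $\phi$ along an infinite trail almost surely exist and
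agree.

Suppose $\phi$ is local and two infinite trails have different averages. By
Step~2, we can choose them so that they meet or are connected through finite
trails. By changing finitely many pairings, we can absorb those finite trails
and then join the past of one infinite trail to the future of the other. This
gives, with positive probability, a trail whose two averages differ, which is a
contradiction. So all infinite trails have a common average $\bar\phi$. By
approximation in $L^1$, this holds for every bounded~$\phi$.

\smallskip
\textit{Step 5: interpolation.}
Let $\sigma_t^T$ be $\sigma_t$ with $T$ swapped. Summing over infinite trails of
density zero,
\[
 \frac{d}{dt}\E f(\sigma_t)
 =\E\sum_T(1-2\xi_T)\bigl(f(\sigma_t^T)-f(\sigma_t)\bigr).
\]
For each translate of $f$ and each trail $T$, assign the change caused by
swapping $T$ to the lexicographically first edge of $T$ in the support. Let
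$\phi(e)$ be the total assigned to $e$. By stationarity, the derivative is the
mean per vertex of $(1-2\xi_T)\phi(e)$ over the edges of these trails. We may
replace $\phi$ here by $\bar\phi$.

The variable $\bar\phi$ is translation invariant, so it is almost surely
determined by the spatial means of local functions. For $0<t<1$, changing
$\xi_T$ for the trail through a given edge preserves null sets. It does not
alter spatial means, but it changes the sign of $\phi$ along $T$. Hence
$\bar\phi=0$ whenever an infinite trail of density zero exists. The derivative
vanishes, which completes the proof.
\end{proof}

The numbers $\mu(f)$ define a stationary ergodic law for $\sigma$ on $G$. Add a
uniform pairing, let $H$ be the union of the infinite trails, and write $\mu$
also for the ergodic law of $(\sigma,H)$. By Lemma~\ref{L:decay}(b), membership
of $H$ is determined locally by the pairing, up to an arbitrarily small
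probability. Consequently:
\begin{itemize}
\item[(P3)] in $G_{V_R}$, the average of a local function of $(\sigma,H)$ over
$RQ$ converges in probability to its $\mu$-mean, for every cube
$Q\subset\Omega$.
\end{itemize}
By Lemma~\ref{L:holes}, the holes, $\rho$ and the extension $\tilde f$ are
approximately local in the same sense. They pass to the limit with the same
bounds, and $H$ is $\mu$-almost surely connected.

\section{Homogenisation}\label{S:hom}

From now on $K=\emptyset$. The walk on $H$ has a divergence-free drift. Kozma
and T\'oth~\cite{KT} and Fehrman~\cite{Fehrman} homogenise such drifts when they
have a square-integrable potential. We must prove that a potential exists, and
we must allow for the holes.

\subsection{A potential for the drift}

Put $b(x)=\frac12\sum_{e\in H,\,e\ni x}s_e$. Let $\chi$ be a vector field
supported away from the boundary, and let
$g_e=\frac12(\chi(e^+)+\chi(e^-))\cdot s_e$. For any function $u$,
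\begin{equation}\label{eq:parts}
 \sum_{e\in H}g_e\bigl(u(e^+)+u(e^-)\bigr)
 =2\sum_xu(x)\,\chi(x)\cdot b(x)
 -\tfrac12\sum_{e\in H}\nabla_eu\;\nabla_e\chi\cdot s_e .
\end{equation}
Let $\eta_j$ be the probability kernel on $\Z^\nu$ proportional to
$\prod_i(2^j-|x_i|)_+$, and let $b_j=b*\eta_j$, so that $b_0=b$. Changing one
coordinate at a time, write $\eta_j-\eta_{j+1}$ as a discrete divergence. The
resulting kernel has support of radius $O(2^j)$, size $O(2^{j(1-\nu)})$ and
Lipschitz constant $O(2^{-j\nu})$. Its convolution with $b$ is a matrix field
$\Phi_j$ satisfying
\begin{equation}\label{eq:Phi}
 \sum_x\phi\,b=\sum_x\Bigl(\sum_{j<n}\Phi_j\Bigr)\nabla\phi+\sum_x\phi\,b_n
\end{equation}
for all finitely supported $\phi$.

\begin{lemma}\label{L:drift}
Suppose $r\ge1$ and $B(o,10r)\subseteq V$. If $\chi$ is supported in $B(o,r)$,
bounded by $1$ and $(1/r)$-Lipschitz, then
$\E\bigl(\sum_x\chi\cdot b\bigr)^2\le Cr^{\nu+1/2}$.
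\end{lemma}
\begin{proof}
Let $C_*$ be the best constant for the given finite $V$. At points further than
$C2^j$ from the boundary, since $\nu\ge3$,
\begin{equation}\label{eq:Phij}
 \E|\Phi_j|^2+4^j\E|b_j|^2\le CC_*2^{-j/2}.
\end{equation}
With $g$ as above, $\sum_x\chi\cdot b=\sum_{T\text{ open}}g(T)$. By (P1) and
Lemma~\ref{L:best}(b), its second moment is at most
$\E\min\{\sum\hat g_e^2,Cr^{2\nu}\}$.

Let $u=u_g$, and use $\ell^2$ norms on $B(o,2r)$. For $w$ supported there,
$\calI(w)\le Cr^2\|w\|^2$. So \eqref{eq:sharp} and \eqref{eq:hardy} show that,
with probability $1-r^{-\omega(1)}$,
\[
 \|\nabla\tilde u\|+r^{-1}\|\tilde u\|\le r^{1/8}\calE(u)^{1/2},
\]
and $\tilde u=u$ on $H$ in this ball. Also
$\calE(u)\le2\sum\hat g_e^2+Cr^\nu$. By \eqref{eq:hat},
\[
 \sum_e\hat g_e^2=\sum_eg_e\hat g_e+\sum_eg_e\bigl(u(e^+)+u(e^-)\bigr).
\]
Apply \eqref{eq:parts}, and then \eqref{eq:Phi} to the components of
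$\tilde u\chi$, with $2^n$ a small constant multiple of $r$. Cauchy--Schwarz
gives
\[
 \sum_e\hat g_e^2\le Cr^{1/4}\Bigl(r^\nu+\Bigl\|\sum_{j<n}\Phi_j\Bigr\|^2
 +r^2\|b_n\|^2\Bigr).
\]
By \eqref{eq:Phij}, the second moment is at most $C(1+C_*)r^{\nu+1/4}$. For $r$
above a constant, this is at most $\frac12(1+C_*)r^{\nu+1/2}$. For smaller $r$
the second moment is bounded. Hence $C_*\le C$.
\end{proof}

Since $|\Phi_j|\le C2^j$, \eqref{eq:Phij} implies
$\E|\Phi_j|^{9/4}\le C2^{-j/4}$. Under $\mu$, the series $\Phi=\sum_j\Phi_j$
therefore converges in $L^{9/4}$, and $\sum\phi\,b=\sum\Phi\nabla\phi$. By
reversal of all arrows, $\E\Phi=0$.

In $G_{V_R}$ we take $2^n\asymp R/\log R$ and $\Phi=\sum_{j<n}\Phi_j$. For $x/R$
in a compact subset of $\Omega$, the variable $\Phi(x)$ is uniformly
approximable in $L^{9/4}$ by local functions of $(\sigma,H)$. Also
$Rb_n(x)\to0$ in $L^{9/4}$, by \eqref{eq:Phij} and $|b_n|\le C$. We fix
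$q=19/10$, whose conjugate exponent $q'$ is less than $9/4$.

\subsection{The limiting energy}

Let $(\sigma,H)$ have law $\mu$. A \textit{solution} is a function $h$ on $H$,
defined up to a constant, such that $M_e=\nabla_eh$ is centred and square
integrable, and $(\sigma,H,M)$ is stationary and ergodic. By \eqref{eq:sharp}
and H\"older's inequality, $h^\sharp\in L^q$. The \textit{slope} and
\textit{flux} of $h$ are
\[
 p=\E\nabla\tilde h(0),\qquad
 j=\E\Bigl(\,\sum_{e^-=0}M_es_e+2\Phi(0)\nabla\tilde h(0)\Bigr).
\]
For a linear function $\ell$, the difference $\tilde\ell-\ell$ is stationary and
vanishes wherever $b\ne0$. Hence
\begin{equation}\label{eq:linear}
 \E\nabla\tilde\ell=\grad\ell,\qquad\E\Phi\nabla\tilde\ell=0 .
\end{equation}

\begin{lemma}\label{L:identity}
Every solution satisfies $\E\sum_{e^-=0}M_e^2=p\cdot j$.
\end{lemma}
\begin{proof}
Let $u(x)=h(x)-p\cdot x$. Let $\zeta(x)=\zeta_0(x/r)$, where $\zeta_0$ is smooth
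and compactly supported with integral $1$. Normalise $\tilde u$ to have mean
zero on a cube of side $O(r)$ containing a neighbourhood of the support. By the
ergodic theorem and the Poincar\'e and Rellich theorems, $\tilde u/r\to0$ in the
averaged $L^q$ norm of this cube, almost surely.

Define $\Psi$ by $\Psi(0)=0$ and $\Psi'(t)=\max\{-r,\min\{t,r\}\}$, and put
$\phi=\zeta\Psi'(\tilde u)$. Since $H$ is balanced and $M$ is centred,
\[
 \sum_e\zeta(e^-)\bigl(\nabla_e\Psi(u)-\Psi'(u(e^-))\nabla_eu\bigr)
 =-\sum_e\Psi(u(e^+))\nabla_e\zeta+\sum_e\phi(e^-)\,p\cdot s_e .
\]
Divide by $r^\nu$ and let $r\to\infty$. The bracket on the left lies in
$[0,\frac12(\nabla_eu)^2]$, and equals the upper bound on all but $o(r^\nu)$
edges. So the left side tends to $\frac12\E\sum_{e^-=0}(\nabla_eu)^2$.

For the first sum on the right, write $\Psi(u(e^+))$ as its average over the two
ends plus $\frac12\nabla_e\Psi(u)$. Apply \eqref{eq:parts} with
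$\chi=\grad\zeta$, and then express $b$ through $\Phi$. The result is at most
\[
 C\sum_x(1+|\Phi|)\bigl(u^\sharp+|\tilde u|/r\bigr)\vartheta
\]
in absolute value. Here the sum is over the cube, and $\vartheta(x)$ is the
maximum of $|\Psi'(\tilde u)|/r$ on $B(x,c_0)$. As $\vartheta\le1$ and
$\vartheta\to0$ in measure, this is $o(r^\nu)$.

The last sum equals
$p\cdot\sum_x\Phi\nabla\phi-\frac12\sum_e\nabla_e\phi\;p\cdot s_e$. The gradients
of $\phi$ differ from $\zeta$ times those of $\tilde u$ by $o(1)$ in the
averaged $L^q$ norm. In the limit we obtain
$\E\sum_{e^-=0}M_e\nabla_eu=2p\cdot\E\Phi\nabla\tilde u$. Now add
$\E\sum_{e^-=0}M_e\,p\cdot s_e$ to both sides and use \eqref{eq:linear}.
\end{proof}

Two solutions can be coupled independently given $(\sigma,H)$. In almost every
ergodic component of the coupling, their linear combinations are solutions. By
Lemma~\ref{L:identity} and connectivity, a solution has slope zero if and only
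if it is constant. Hence the slopes form a subspace of $\R^\nu$, a solution is
determined by its slope, and $j=\kappa p$ for a linear map $\kappa$ on this
subspace. Moreover, $p\cdot\kappa p>0$ for $p\ne0$.

We now return to $G_{V_R}$, with $a$ as in \eqref{eq:a}.

\begin{lemma}\label{L:energy}
The map $\kappa$ is a symmetric positive definite matrix on $\R^\nu$, and
$R^{-\nu}\sum_{e\in H}\hat a_e^2\to v(A)$ in $L^1$. For any random sets $E_R$ of
edges of $H$ with $R^{-\nu}|E_R|\to0$ in probability, we have
$R^{-\nu}\sum_{e\in E_R}\hat a_e^2\to0$ in $L^1$.
\end{lemma}
\begin{proof}
Let $u=u_a$. For a second field $A'$, define $a'$ as in \eqref{eq:a} and put
\begin{equation}\label{eq:W}
 W_R(A,A')=R^{-\nu}\Bigl(\sum_ea'_ea_e+2\sum_{e,e'}a'_e\varGamma(e,e')a_{e'}\Bigr).
\end{equation}
By \eqref{eq:hat}, $W_R(A,A)=R^{-\nu}\sum\hat a_e^2$. This is always at most
$R^C$, so we may ignore the event $\max\rho>R^{1/2}$. Then \eqref{eq:parts} gives
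\begin{equation}\label{eq:W2}
 R^\nu W_R(A,A')=\sum_ea'_e\hat a_e+2\sum_x\tilde u(x)A'(x/R)\cdot b(x)
 +O\Bigl(R^{-1}\sum_e|\nabla_eu|\Bigr).
\end{equation}

Normalise sums by $R^{-\nu}$ in the following norms. By \eqref{eq:sharp},
H\"older's inequality and Poincar\'e's inequality,
\[
 \|\tilde u/R\|_q+\|u^\sharp\|_q\le N_R\bigl(R^{-\nu}\calE(u)\bigr)^{1/2},
\]
where $N_R$ is $C$ times the average of $\rho^C$ over $B(0,CR)$. With
\eqref{eq:Phi} and \eqref{eq:W2}, this gives
\[
 W_R(A,A)\le C+CN_R^2\bigl(\|\Phi\|_{q'}+\|Rb_n\|_{q'}\bigr)^2,
\]
where the last two norms are taken near the support of $A$. So $W_R(A,A)$ is
bounded in $L^{1+c}$ for some $c>0$, and it suffices to prove convergence in
probability.

By (P3), every subsequence has a further one along which the following hold
almost surely. The averages of local functions over rational cubes converge to
their $\mu$-means. So do the averages of $|\Phi-\sum_{j<i}\Phi_j|^{q'}$ for each
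$i\ge0$. Also $N_R$ is bounded, and $\|Rb_n\|_{q'}\to0$ on compact subsets. Fix
such a sequence of configurations.

Passing to a subsequence again, $\tilde u(R\,\cdot)/R$ converges in $L^q$ to some
$U\in W^{1,q}(\R^\nu)$ that vanishes outside $\Omega$. We may also assume that,
for uniform $x\in V_R$, the point $x/R$ and the configuration
$(\sigma,H,\hat a)$ seen from $x$ converge jointly in law to $(y,\sigma,H,M)$.
Given $y$, this limit is stationary and $(\sigma,H)$ has law $\mu$. The field $M$
is a centred square-integrable gradient. Since $\mu$ is ergodic, almost every
ergodic component is a solution. By \eqref{eq:linear}, its slope $p$ satisfies
\[
 \bar p(y):=\E(p\mid y)=A(y)+\grad U(y).
\]
Thus $\int A=\int\bar p$ is a slope. As $A$ is arbitrary, $\kappa$ is defined on
all of $\R^\nu$.

By Fatou's lemma, Lemma~\ref{L:identity} and Jensen's inequality,
\begin{equation}\label{eq:fatou}
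 \liminf W_R(A,A)\ge\int_\Omega\E\Bigl(\,\sum_{e^-=0}M_e^2\Bigm|y\Bigr)dy
 \ge\int_\Omega\bar p\cdot\kappa\bar p .
\end{equation}
In particular $U\in H_0^1(\Omega)$.

Insert \eqref{eq:Phi} into \eqref{eq:W2}. The term in which the difference falls
on $A'$ vanishes in the limit, because $\tilde u/R$ converges strongly in $L^q$
and $\Phi\to0$ weakly in $L^{q'}$. The term with $b_n$ vanishes too. The
remaining terms are uniformly integrable and converge to the flux, by
\eqref{eq:linear}. Hence
\begin{equation}\label{eq:Wlim}
 W_R(A,A')\to\int_\Omega A'\cdot\kappa\bar p .
\end{equation}

Next take $A'=\grad\psi$ with $\psi\in C_c^\infty(\Omega)$, and put
$\phi(x)=R\psi(x/R)$. Then $a'_e=\nabla_e\phi+O(R^{-2})$. Since $H$ is balanced
and $\hat a$ is centred,
\[
 \sum_e\nabla_e\phi\,\bigl(a_e+2u(e^+)\bigr)
 =\sum_ea_e\bigl(\phi(e^+)+\phi(e^-)\bigr).
\]
This is $o(R^\nu)$ by \eqref{eq:parts}, \eqref{eq:Phi} and the weak convergence
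of $\Phi$. So $\dv\kappa(A+\grad U)=0$, which determines $U\in H_0^1(\Omega)$
uniquely. It follows that \eqref{eq:Wlim} holds in probability along the whole
sequence. Moreover,
\[
 W_R(A,A)\to\int A\cdot\kappa\bar p=\int\bar p\cdot\kappa\bar p .
\]
Thus equality holds in \eqref{eq:fatou}, so no positive part of the energy can
be carried by $o(R^\nu)$ edges. This proves the last assertion.

Finally, reversing all arrows transposes $\varGamma$. By \eqref{eq:W},
$W_R(A,A')$ and $W_R(A',A)$ therefore have the same law. Take $A=\kappa^{-1}F$
and $A'=\kappa^{-1}F'$ with $F,F'$ divergence-free, so that $U=0$. Then
\eqref{eq:Wlim} shows that $\int F\cdot\kappa^{-1}F'$ is symmetric in $F,F'$.
Since $\nu\ge3$, any two vectors $z,z'$ are orthogonal to some $\xi\ne0$. There
are compactly supported divergence-free fields equal to
$z\psi(x)\cos(t\xi\cdot x)$ and $z'\psi(x)\cos(t\xi\cdot x)$ up to $O(1/t)$.
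Letting $t\to\infty$ shows that $\kappa$ is symmetric. Hence
$\int\bar p\cdot\kappa\bar p=v(A)$.
\end{proof}

\section{Closed trails}

In this section, $\varLambda$ and $\varTheta$ refer to the digraph $H$ in
$G_{V_R}$.

\begin{lemma}\label{L:closed}
We have $\E\varLambda(a)=o(R^\nu)$, and \eqref{eq:goal1} holds.
\end{lemma}
\begin{proof}
A closed walk $T$ of length $n$ has zero displacement, so
\begin{equation}\label{eq:area}
 |a(T)|\le Cn^2/R .
\end{equation}
A closed trail with no vertex in $H$ lies in a single hole. By the moment bounds
on $\rho$, such trails contribute $O(R^{-2})$ to \eqref{eq:goal1}.

Given $\sigma$, the probability that $H=D$ is proportional to $Z(D)$ times the
number of pairings of the remaining edges. Hence
$\Pr(H=D\mid\sigma)Z(D-T)/Z(D)$ is the conditional probability that $H=D-T$ and
that $T$ is one of the closed trails. So $\E\varLambda(a)$ is the expected sum
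of $a(T)^2$ over the closed trails with a vertex in $H$. It remains to bound
this.

In the same way, the expectation of the double sum in Lemma~\ref{L:best}(c) is
the expected sum of $a(T)a(T')$ over distinct closed trails for which
$H\cup T\cup T'$ is connected. This is zero by (P1). Therefore
$\E\varLambda(a)\le\E\varTheta(a)$.

For $\lambda\ge0$, define $\varTheta_\lambda$ by using
$\varGamma_\lambda=(L+\lambda)^{-1}$ in place of $\varGamma$. Expanding the
inverse gives
\[
 \varTheta_\lambda(g)=\sum_T\frac{g(T)^2}{|T|}\prod_{e\in T}\frac1{d_{e^-}+\lambda},
\]
where the sum is over rooted closed walks of $H$ that avoid $\partial$. In
particular $\varTheta_\lambda(a)=\varTheta_\lambda(\hat a)$. For
$\lambda=R^{-1/4}$, \eqref{eq:area} gives
$\varTheta_\lambda(a)\le CR^{\nu-2}\lambda^{-4}=o(R^\nu)$.

Put $M=\hat a$. Since $M$ is centred,
\begin{equation}\label{eq:Theta}
 \varTheta_\lambda(M)=\sum_eM_e^2\varGamma_\lambda(e,e)
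 +\sum_{e,e'}M_eM_{e'}\,\nabla_e\varGamma_\lambda(\cdot,e'^-)\,
 \nabla_{e'}\varGamma_\lambda(\cdot,e^-).
\end{equation}
All these quantities are at most $R^C$, so we may assume the event in
Lemma~\ref{L:decay}(c). Then $\varGamma(\cdot,y)$ and
$\varGamma_\lambda(\cdot,y)$ have maximum and energy at most $CR^\eps$. Their
difference is $\varGamma w$, where $w=\lambda\varGamma_\lambda(\cdot,y)$. We have
$\|w\|_1\le1$ and $\|w\|_\infty\le C\lambda R^\eps$. By \eqref{eq:dual}, both
$\max\varGamma w$ and $\calE(\varGamma w)^{1/2}$ are at most
$CR^{2\eps}\lambda^{1/6}$. Cauchy--Schwarz in \eqref{eq:Theta} now gives
\[
 |\varTheta_0(M)-\varTheta_\lambda(M)|\le CR^{3\eps}\lambda^{1/6}\sum_eM_e^2 .
\]
For small $\eps$, the expectation of this is $o(R^\nu)$ by
Lemma~\ref{L:energy}.
\end{proof}

\section{The contribution of a single open trail}

It remains to show that no open trail contributes a positive part of the
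variance. The block decomposition below is in the manner of Peligrad and
Utev~\cite{PU}.

\begin{lemma}\label{L:lindeberg}
Statement \eqref{eq:goal3} holds.
\end{lemma}
\begin{proof}
Let $M_e=\hat a_e$ if $e^-\ne\partial$ and $|\hat a|\le\log R$ on all edges
leaving $e^-$. Otherwise let $M_e=0$. Both $M$ and $M'=\hat a-M$ are centred, and
$a(T)=M(T)+M'(T)$ for every open trail. By Lemmas~\ref{L:best}(b)
and~\ref{L:energy},
\[
 \E\sum_{T\text{ open}}M(T)^2=O(R^\nu),\qquad
 \E\sum_{T\text{ open}}M'(T)^2=o(R^\nu).
\]
It therefore suffices to show that, with probability $1-R^{-\omega(1)}$,
\begin{equation}\label{eq:max}
 \max_{T\text{ open}}|M(T)|\le R^{\nu/2-1/10}.
\end{equation}

Fix $\eps=1/100$ and explore the trail from a given edge leaving $\partial$. Call
a state \textit{regular} if its digraph, and every digraph reached by one
possible step, satisfies the conclusion of Lemma~\ref{L:occupation} with
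$\beta=R^\eps$. Let $\tau$ be the number of steps until the trail ends or the
state is not regular. By Lemma~\ref{L:decay}(c), with probability
$1-R^{-\omega(1)}$ no exploration meets an irregular state.

Start from any regular state, with digraph $D$, and let $D_t$ be the digraph
after $t$ steps. By Lemma~\ref{L:best}(a), at every time $t\le\tau$ the
conditional expected number of later edges with tail in a set $W$ is at most
$CR^\eps|W|^{2/3}$. Repeated use of Markov's inequality shows that the number of
steps from $W$ up to time $\tau$ has an exponential tail on this scale.

Let $g$ be an edge function with $|g|\le1$. Let $g^D$ be obtained by subtracting,
at each vertex, the mean of $g$ over the edges leaving it in $D$. Let
$\varSigma_n$ be the sum of $g^D$ over the first $\min\{n,\tau\}$ steps. Fix
$p\ge2$, and let $\phi(n)$ be the supremum of $\|\varSigma_n\|_{L^p}$ over all
such $g$ and all regular states.

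For $t\le n$, the difference $g^D-g^{D_t}$ is bounded by $2$. It is supported on
the edges leaving the at most $n$ vertices visited so far. By
Lemma~\ref{L:best}(a), the sum of $g^{D_t}$ over the rest of the trail has
conditional mean zero. Applying this at times $0$ and $\min\{n,\tau\}$ gives
$|\E\varSigma_n|\le CR^\eps n^{2/3}$.

Now divide $\ell n$ steps into $\ell$ blocks. In the block starting at time $t$,
replace $g^D$ by $g^{D_t}$ and subtract the conditional mean. These changes have
total $L^p$ norm at most $C_{p,\ell}R^\eps n^{2/3}$, and they leave martingale
differences. By Burkholder's inequality,
\[
 \phi(\ell n)\le C_p\sqrt\ell\,\phi(n)+C_{p,\ell}R^\eps n^{2/3}.
\]
Choose $\ell$ with $C_p\sqrt\ell\le\frac12\ell^{2/3}$. By induction,
$\phi(n)\le C_pR^\eps n^{2/3}$ for all powers $n$ of~$\ell$.

Take $g=M/\log R$ and $n\asymp R^{2\nu/3+2\eps}$. The exponential tail for
$W=V_R$ gives $\Pr(\tau>n)=R^{-\omega(1)}$. Since $\nu\ge3$,
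\[
 \phi(n)\le C_pR^{4\nu/9+3\eps}\le C_pR^{\nu/2-1/8}.
\]
As $p$ is arbitrary, Markov's inequality and a union bound over the edges leaving
$\partial$ give \eqref{eq:max}. This completes the proof.
\end{proof}

\end{document}
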